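\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}{Claim}
\newtheorem*{fmc}{Fat Minor Conjecture}

\newcommand{\dist}{\mathsf{dist}}
\newcommand{\Ball}{\mathsf{Ball}}
\newcommand{\ex}{\mathsf{ex}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Af}{\mathbb{A}}

\title{The Fat Minor Conjecture for planar and bounded genus graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The Fat Minor Conjecture of Georgakopoulos and Papasoglu asserts that a graph with no $K$-fat $H$-minor is quasi-isometric to a graph with no $H$-minor. It is known for only a few families of graphs $H$, and it is false in general, even for host graphs of treewidth $6$. We prove that it holds for \emph{every} $H$ when the host graph is planar or, more generally, embeddable in a fixed surface. For planar graphs, the constant of the quasi-isometry is linear in $K$. In particular, the Coarse Kuratowski Conjecture holds for graphs of bounded genus.

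We start from the method by which Bla\v{z}ej, Pilipczuk, and Protopapas proved a coarse Menger's Theorem on surfaces: a large wall certifies distances topologically, and paths can be combed into it. This reduces the problem to bounded treewidth, where we construct the quasi-isometry by a pumping argument.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many basic properties of graphs, such as planarity or having treewidth at most $k$, are characterized by excluded minors. \emph{Coarse graph theory} asks whether such characterizations survive when graphs are viewed as metric spaces and considered up to quasi-isometry. The role of minors is then played by \emph{$K$-fat minors}, in which parts of the model that would normally be disjoint must be at distance at least $K$. A graph that is quasi-isometric to an $H$-minor-free graph excludes $H$ as a $K$-fat minor, where $K$ depends only on the constant of the quasi-isometry. Georgakopoulos and Papasoglu~\cite{GP} proposed the converse.

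\begin{fmc}
For every graph $H$ and every $K\geq 1$ there is $\lambda$ such that every graph with no $K$-fat $H$-minor is $\lambda$-quasi-isometric to a graph with no $H$-minor.
\end{fmc}

Davies, Hickingbotham, Illingworth, and McCarty~\cite{DHIM} disproved the conjecture. Albrechtsen and Davies~\cite{AD} showed that it remains false if the target graph is only required to exclude some larger minor. Albrechtsen, Distel, and Georgakopoulos~\cite{ADGsmall} refuted it for graphs $H$ as small as the octahedron $K_{2,2,2}$. There are also positive results.
\begin{itemize}
\item The conjecture holds when $H$ is a cycle or a star~\cite{GP}, $K_{2,3}$~\cite{CDNRV}, $K_4$ minus an edge~\cite{FP}, $K_4$~\cite{AJKW}, or $K_{2,t}$~\cite{ADGK2t}. For disjoint unions of cycles, see the recent coarse Erd\H{o}s--P\'osa theorem~\cite{ABBD}.
\item Versions of it hold for highly symmetric host graphs, such as Cayley graphs of finitely presented groups~\cite{AH,MacManus}.
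\end{itemize}

The counterexamples above all derive from the non-planar graphs with which Nguyen, Scott, and Seymour~\cite{NSS} refuted the Coarse Menger's Conjecture. For that conjecture, restricting the topology of the host graph has proved effective. Bla\v{z}ej, Pilipczuk, and Protopapas~\cite{BPP} established its weak form on every fixed surface, and Liu~\cite{Liu} independently did so in every proper minor-closed class. This raises the question of whether the Fat Minor Conjecture holds on surfaces. As far as we know, this was open even for planar host graphs and $H=K_{2,2,2}$.

\paragraph*{Our contribution.}
We answer the question affirmatively. In fact, one target graph serves for all $H$ of a given size.

\begin{theorem}\label{thm:main}
For every surface $\Sigma$ and all integers $h,K\geq 1$ there is $\lambda$ such that the following holds. Every graph $G$ embeddable in $\Sigma$ is $\lambda$-quasi-isometric to a graph $\Gamma$ such that every minor of $\Gamma$ on at most $h$ vertices is a $K$-fat minor of $G$. If $\Sigma$ is the sphere, then one can take $\lambda=c_hK$, where $c_h$ depends only on $h$.
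\end{theorem}

Unlike the weak coarse Menger's Theorem, Theorem~\ref{thm:main} does not extend to all proper minor-closed classes. Indeed, the graphs of~\cite{NSS} have treewidth at most $6$, and by~\cite{ADGsmall} they violate the Fat Minor Conjecture for $H=K_{2,2,2}$.

Every minor-closed class has finitely many minor-minimal obstructions~\cite{GM20}, so we obtain the following.

\begin{corollary}
For every surface $\Sigma$, minor-closed class $\Cc$, and $K\geq 1$, there is $\lambda$ with the following property. If $G$ is embeddable in $\Sigma$ and has no obstruction for $\Cc$ as a $K$-fat minor, then $G$ is $\lambda$-quasi-isometric to a member of $\Cc$.
\end{corollary}

When $\Cc$ is the class of planar graphs, this is the Coarse Kuratowski Conjecture of~\cite{GP} for graphs of bounded genus. Our $\lambda$ depends on $\Sigma$, so we do not settle that conjecture in general.

String graphs are quasi-isometric to planar graphs with an absolute constant~\cite{CCTZ,Davies}, and such a quasi-isometry changes fatness by at most a constant factor. This gives a second consequence.

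\begin{corollary}
The Fat Minor Conjecture holds for string graphs, with $\lambda$ linear in $K$.
\end{corollary}

\section*{Overview of the approach}

The proof in~\cite{BPP} distinguishes two situations. Where the graph has a large wall, the rows and columns of the wall force suitably routed paths to be far apart, whatever else is drawn between them. Paths arriving from elsewhere are first combed onto the wall. The rest of the graph has small separators and is processed bottom-up along a tree. We use the same division, but the bottom-up part must now produce a quasi-isometry instead of a hitting set.

A planar graph of large treewidth contains every small planar graph as a fat minor, so we may take $\Gamma=G$. The real content of the planar case therefore lies in graphs of bounded treewidth.

\paragraph*{Free ports.}
We cut the sphere recursively into disks. The boundary of each disk meets $G$ in a few small connected pieces, called \emph{ports}. A port is \emph{free} if every small fat model in the disk can be redrawn so that it reaches this port through an additional fat edge. We stretch every free port into an edge and contract everything else. An induction shows that small minors of the resulting graph are fat minors of $G$.

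The main task is to show that the contracted pieces have bounded diameter. A piece of large diameter crosses many nested disks. We find two of them that admit the same fat models and whose ports are joined by pairwise distant paths. A model in the outer disk can then be replaced by one in the inner disk, which leaves room for the additional edge. Here we need exactly one path per port, so a weak form of Menger's Theorem does not suffice. We prove an exact form for an annulus in Section~\ref{sec:annulus}.

\paragraph*{Beyond planar graphs.}
When $H$ is not planar, a large wall no longer finishes the proof. Instead, combing lets us move any model away from the center of a wall. Consequently, we can subdivide all edges that lie deep inside walls without creating new fat minors. We then delete irrelevant vertices until the treewidth is bounded, apply the previous argument, and put the deleted vertices back.

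\paragraph*{Related techniques.}
Our decomposition into disks is a variant of the linked decompositions of Thomas~\cite{Thomas}. It is built from well-linked sets, as in the work of Korhonen~\cite{Korhonen}. Folios come from~\cite{GM13}, and pumping between linked separations of the same type is a known way of bounding obstructions~\cite{Lagergren}. Section~\ref{sec:annulus} builds on the winding-number method of McDiarmid, Reed, Schrijver, and Shepherd~\cite{MRSS}; the corresponding statement for a disk is due to Nguyen, Scott, and Seymour~\cite{NSSdisc}. Liu~\cite{Liu} also uses rescaling to improve the dependence on the distance parameter.

\section{Preliminaries}\label{sec:prelims}

All graphs are finite. They are simple, except that auxiliary graphs may have loops and parallel edges. A vertex set is \emph{connected} if it is non-empty and induces a connected subgraph. We write $\Ball^r(X)$ for the set of vertices at distance at most $r$ from $X$. A quantity is \emph{bounded} if it is at most a function of the parameters fixed in the context; the bound never depends on $G$. For surfaces and embeddings, see~\cite{MT}.

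\paragraph{Fat minors.}
A \emph{$K$-fat model} of $H$ in $G$ assigns a connected set $M_z\subseteq V(G)$ to each $z\in V(H)\cup E(H)$. The \emph{edge set} $M_e$ must meet the \emph{vertex set} $M_x$ whenever $x$ is an end of $e$, and any other two of the sets must be at distance at least $K$. If such a model exists, then $H$ is a \emph{$K$-fat minor} of $G$. Edge sets can be shrunk to paths, so this agrees with the usual definition.

With $h$ fixed, call $\Gamma$ \emph{$K$-faithful} to $G$ if every minor of $\Gamma$ on at most $h$ vertices is a $K$-fat minor of $G$. This property is preserved by disjoint unions. We assume throughout that $h\geq 6$, so that a graph faithful to a planar graph is planar.

\paragraph{Quasi-isometries.}
A map $f\colon V(G)\to V(\Gamma)$ is a \emph{$\lambda$-quasi-isometry} if every vertex of $\Gamma$ is within distance $\lambda$ of its image and, for all $u,v$,
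\[\dist_G(u,v)/\lambda-\lambda\leq \dist_\Gamma(f(u),f(v))\leq \lambda\,\dist_G(u,v)+\lambda.\]
Two vertex sets \emph{touch} if they intersect or are joined by an edge. We use a result of Chang, Conroy, Tan, and Zheng; see also Davies~\cite{Davies}.

\begin{proposition}[{\cite[Lemma 2.1]{CCTZ}}]\label{prop:cluster}
There is an integer $\alpha$ with the following property. For every planar graph $\Gamma$ and every family of connected vertex sets, called regions, $V(\Gamma)$ can be partitioned into connected clusters so that
\begin{itemize}
\item any two regions meeting a common cluster are at distance at most $\alpha$ in the graph on the regions in which touching regions are adjacent; and
\item any two vertices of a region are joined by a path that meets at most $\alpha$ clusters.
\end{itemize}
\end{proposition}

\begin{corollary}\label{cor:regions}
Let $G$ be connected, let $\Gamma$ be planar, and let $(R_v)_{v\in V(G)}$ be connected sets covering $V(\Gamma)$. Let $a,b\geq 1$ be integers. Suppose that $R_u\cap R_v\neq\emptyset$ whenever $\dist_G(u,v)\leq a$, and that $\dist_G(u,v)\leq b$ whenever $R_u$ and $R_v$ touch. Then $\Gamma$ has a contraction $\Gamma'$ such that every map $f$ sending each $v$ to the image of some vertex of $R_v$ satisfies
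\[\frac{\dist_G(u,v)}{(\alpha+1)b}-1\leq\dist_{\Gamma'}(f(u),f(v))\leq\alpha\Big(\frac{\dist_G(u,v)}{a}+2\Big).\]
Moreover, every vertex of $\Gamma'$ is within distance $\alpha$ of the image of $f$.
\end{corollary}
\begin{proof}
Contract the clusters. The image of every region then has diameter at most $\alpha$, which gives the upper bound and the last assertion. A path of length $n$ from $f(u)$ to $f(v)$ yields a chain of touching regions from $R_u$ to $R_v$ of length at most $(n+1)\alpha+n$. This gives the lower bound.
\end{proof}

\paragraph{Railed nests.}
Let $G$ be embedded in a surface. A \emph{railed nest} consists of disjoint cycles $C_1,\ldots,C_p$ bounding closed disks $\Delta_1\subseteq\dots\subseteq\Delta_p$, together with disjoint $C_1$-$C_p$-paths called \emph{rails}. Each rail must intersect each cycle in a path. The rails are numbered in their cyclic order. The nest has \emph{order} $t$ if it has $t$ cycles and $t$ rails.

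Select some cycles and some rails whose indices differ by at least $R$, cyclically in the case of rails, and omit the first and last $R$ cycles. Viewing their intersections as vertices, we get a cylindrical grid, which we call an \emph{$R$-sparse grid} of the nest. The next observation is the principle behind the scattered connectors of~\cite{BPP}.

\begin{observation}\label{obs:grid}
A $1$-fat model in an $R$-sparse grid gives an $R$-fat model in $G$.
\end{observation}
\begin{proof}
Replace each set by the union of the paths of $G$ that represent the vertices and edges it spans. Two disjoint vertices or edges of the grid have disjoint ranges in at least one coordinate. A path of $G$ between them therefore meets $R+1$ of the cycles or $R+1$ of the rails.
\end{proof}

Every planar graph $J$ has a $1$-fat model in a large enough cylindrical grid, obtained by approximating a drawing. Suppose further that $J$ is drawn in a disk and meets its boundary only in some leaves. Then the sets of these leaves can be prescribed vertices of the outer cycle, provided that these vertices are in the right cyclic order and far enough apart. The required sizes depend only on $|V(J)|$.

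\section{Decomposing the sphere into disks}\label{sec:disks}

In Sections~\ref{sec:disks} to~\ref{sec:planar} we fix positive integers $w,h,K,q$. We also fix a connected graph $G$ embedded in the sphere, with at least one edge and treewidth at most $w$, and a set $S\subseteq V(G)$ with $|S|\leq q$. The set $S$ is needed only for other surfaces. Put
\[L\coloneqq 12(4w+11)^2K+1\qquad\text{and}\qquad c\coloneqq(8w+20)L.\]

\paragraph{Triangles and costs.}
Place a \emph{face vertex} in each face of $G$ and join it by a \emph{spoke} to each corner of the face. Every face of the resulting graph $\widehat G$ is a triangle consisting of one edge of $G$ and two spokes. Let $\Tt$ be the set of these triangles, viewed as the vertex set of the dual of $\widehat G$.

Edges of $G$ have \emph{cost} $1$, and spokes have cost $L$. For disjoint $X,Y\subseteq\Tt$, let $\kappa(X,Y)$ be the total cost of the edges having $X$ on one side and $Y$ on the other. Let $\partial X$ be the subgraph formed by the edges between $X$ and $\Tt-X$. The \emph{cost} of $X$ is $\kappa(X)\coloneqq\kappa(X,\Tt-X)$. Like every cut function, $\kappa$ satisfies
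\begin{equation}\label{eq:submod}
\kappa(X)+\kappa(Y)\geq\max\{\kappa(X\cap Y)+\kappa(X\cup Y),\ \kappa(X-Y)+\kappa(Y-X)\}.
\end{equation}
We call $X$ a \emph{disk} if both $X$ and $\Tt-X$ are connected in the dual. Then $\partial X$ is a cycle, and we identify $X$ with the closed disk covered by its triangles. Let $G_X$ be the part of $G$ drawn in $X$, and put $G_\Tt\coloneqq G$.

\paragraph{Solid sets.}
A non-empty set $X\subsetneq\Tt$ is \emph{solid} if it cannot be partitioned into two sets that are both cheaper than $X$. Equivalently, every partition $X_1,X_2$ of $X$ satisfies
\begin{equation}\label{eq:solid}
\kappa(X_1,X_2)\geq\min\{\kappa(X_1,\Tt-X),\ \kappa(X_2,\Tt-X)\}.
\end{equation}
Solid sets are connected, and singletons are solid disks.

\begin{observation}\label{obs:uncross}
Let $X$ be solid. For every $Y\subseteq\Tt$, one of $Y\cup X$ and $Y-X$ costs at most $\kappa(Y)$. Further, if $X$ is covered by two disjoint sets, then $X$ can be moved entirely into one of them without increasing the cost of either.
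\end{observation}
\begin{proof}
By~\eqref{eq:submod}, $\kappa(X\cap Y)\geq\kappa(X)$ implies $\kappa(Y\cup X)\leq\kappa(Y)$, and $\kappa(X-Y)\geq\kappa(X)$ implies $\kappa(Y-X)\leq\kappa(Y)$. One of the two premises holds because $X$ is solid. For the second assertion, name the sets $Y_1,Y_2$ so that $\kappa(X\cap Y_1)\geq\kappa(X)$. Apply the first implication to $Y_1$ and the second to $Y_2$.
\end{proof}

Two sets \emph{overlap} if they intersect and neither contains the other. A family that contains $\Tt$ and has no overlapping pair forms a rooted tree under inclusion.

\begin{lemma}\label{lem:decomposition}
There is a family $\Dd$ with no overlapping pair, consisting of $\Tt$ and of disks and containing all singletons, such that:
\begin{enumerate}
\item[(D1)] every member costs at most $c$;
\item[(D2)] every member has at most $4^c+1$ children; and
\item[(D3)] for all disks $D'\subseteq D$ in $\Dd$, the minimum of $\kappa(X)$ over all sets $X$ with $D'\subseteq X\subseteq D$ is attained by a member of $\Dd$.
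\end{enumerate}
\end{lemma}
\begin{proof}
Start with $\{\Tt\}$. Go through all solid disks in order of non-decreasing cost, adding each one that overlaps no disk added before.

\smallskip\noindent\textbf{(D1).}
Let $m\coloneqq w+2$, and suppose that a solid disk $D$ costs more than $c=4(2m+1)L$. Divide $\partial D$ into four consecutive paths $A_1,\ldots,A_4$, each costing more than $2mL$. By~\eqref{eq:solid}, a path through the interior of $D$ between two vertices of $\partial D$ costs at least as much as one of the two boundary paths between them. Hence every $A_1$-$A_3$-path in $D$ costs more than $2mL$, and so has more than $2m$ edges.

Suppose that a set $Z$ of fewer than $m$ vertices meets all $A_2$-$A_4$-paths of $G_D$. Since $D$ is triangulated, the Hex lemma gives an $A_1$-$A_3$-path that uses only face vertices and vertices of $Z$. This path has at most $2|Z|$ edges, a contradiction. By Menger's Theorem, $G_D$ has $m$ disjoint $A_2$-$A_4$-paths, and likewise $m$ disjoint $A_1$-$A_3$-paths. The unions of one path of each kind form a bramble of order at least $w+2$. This contradicts the bound on the treewidth.

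\smallskip\noindent\textbf{(D2).}
Suppose that $D$ has more than $4^c+1$ children. Choose a child $D_0$ such that $O\coloneqq(\Tt-D)\cup D_0$ is connected. By Observation~\ref{obs:uncross}, a union of children that is not solid splits into two cheaper unions of children. As $\kappa(D-D_0)\leq 2c$, repeated splitting partitions $D-D_0$ into at most $4^c$ solid unions of children. One of them, $X$, contains at least two children.

Let $O'$ be the component of $\Tt-X$ containing $O$, and let $X'\coloneqq\Tt-O'$. Then $X'$ is a disk and a union of children, and $X\subseteq X'\subseteq D-D_0$. Every edge of $\partial X'$ lies between $X$ and $O'$, so~\eqref{eq:solid} for $X$ implies~\eqref{eq:solid} for $X'$. Thus $X'$ is a solid disk that is not in $\Dd$ and overlaps no member of $\Dd$, a contradiction.

\smallskip\noindent\textbf{(D3).}
Let $\mu$ be the minimum. Every minimizer $X$ is solid. Otherwise we could split $X$ into two cheaper parts and move $D'$ into one of them. Also, $\Tt-X$ is connected, as otherwise we could add to $X$ a component not containing $\Tt-D$. So every minimizer is a solid disk.

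Let $\Dd_\mu$ consist of the members of cost at most $\mu$, and choose a minimizer $X$ overlapping as few of them as possible. If it overlaps none, then $X\in\Dd$ by construction. Otherwise, let $A\in\Dd_\mu$ be maximal among those it overlaps. Then $A\subseteq D$ and $A\not\subseteq D'$. If $D'\subseteq A$, then $A$ is a minimizer and we are done.

So assume that $A\cap D'=\emptyset$. By Observation~\ref{obs:uncross}, some $X'\in\{X\cup A,X-A\}$ is a minimizer. It overlaps no subset of $A$. Members of $\Dd_\mu$ that strictly contain $A$ contain $X$, by the maximality of $A$, and hence contain $X'$. Members that are disjoint from $A$ and overlap $X'$ also overlap $X$. This contradicts the choice of $X$.
\end{proof}

\section{Finding distant paths in an annulus}\label{sec:annulus}

For disks $Y\subseteq X$, let $A(X,Y)$ be the part of $\widehat G$ drawn in $X$ and outside the interior of $Y$. The cycles $\partial X$ and $\partial Y$ may intersect. A cycle of $A(X,Y)$ is \emph{essential} if it separates the interior of $Y$ from the exterior of $X$.

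Fix a dual path from $Y$ to $\Tt-X$. For a walk $Q$ in $A(X,Y)$, let $\eta(Q)$ be its signed number of crossings with that path. Thus $\eta$ equals $\pm1$ on essential cycles and $0$ on all other cycles.

\begin{lemma}[Annulus Lemma]\label{lem:annulus}
Let $k,d\geq1$ be integers, and let $A=A(X,Y)$, where each of $\partial X,\partial Y$ contains a face vertex. Give each edge of $A$ a \emph{weight} in $\{0,1\}$, so that spokes and edges of $\partial X\cup\partial Y$ have weight $0$. Suppose that every essential cycle with fewer than $k$ face vertices has weight more than $8(k+1)^2d$. Then $A\cap G$ contains $k$ paths from $\partial X$ to $\partial Y$ such that every walk in $A\cap G$ between two of them has weight more than $d$.
\end{lemma}
\begin{proof}
The \emph{rank} $r(Q)$ of a walk is half the number of spokes it traverses. For a cycle, this is its number of face vertices. The \emph{excess} of $Q$ is $\ex(Q)\coloneqq r(Q)-k\eta(Q)$. A \emph{step} is a walk of rank $1$ and weight at most $d$ that starts and ends at face vertices.

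\begin{claim}\label{cl:excess}
Every closed concatenation of steps has non-negative excess.
\end{claim}
\begin{proof}[Proof of the claim]
Let $\gamma$ be a counterexample. Call an essential cycle \emph{tight} if it has rank $k$ and weight at most $2(k+1)^2d$. Let $\Cc$ be a maximal family of disjoint tight cycles, and let $U$ be the set of their vertices. Orient them so that $\eta=1$; then each has excess $0$. So there is a function $p$ on $U$ such that the forward path from $x$ to $y$ along a cycle of $\Cc$ has excess $p(y)-p(x)$.

We first find a simpler closed walk $\gamma'$ of negative excess. If $\gamma$ avoids $U$, put $\gamma'\coloneqq\gamma$. Otherwise, cut $\gamma$ into \emph{arcs} at all its visits to $U$. Give an arc $Q$ from $x$ to $y$ the value $\ex(Q)+p(x)-p(y)$. These values sum to $\ex(\gamma)<0$.

The cycles of $\Cc$ are nested, so the ends of an arc lie on one cycle or on two consecutive cycles. The arcs from a cycle to the next can be paired with the arcs going back. Hence some arc with both ends on one cycle, or some pair, has negative total value. Close it up by one or two forward paths along $\Cc$, possibly trivial. The resulting closed walk $\gamma'$ has excess equal to that value.

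Let $m\coloneqq\eta(\gamma')$, so that $r(\gamma')\leq km-1$ and $m\geq1$. A subwalk of $\gamma$ of rank $r$ has weight at most $(r+1)d$. So the parts of $\gamma'$ taken from $\gamma$ have total weight at most $(km+1)d$. The forward paths have total weight at most $4(k+1)^2d$.

Split $\gamma'$ at repeated vertices into cycles and edges traversed back and forth. At least $m$ of the pieces are essential cycles. No vertex of $U$ is repeated on $\gamma'$, so each forward path stays in one piece. Hence at most two pieces meet $U$.

Suppose that $m\geq4k+2$, and take $n\coloneqq m-2$ essential pieces avoiding $U$. Their total rank is less than $km\leq(k+\frac12)n$, and their total weight is at most $(k+1)nd$. By averaging, one of them satisfies
\[\text{rank}+\frac{\text{weight}}{2(k+1)d}<k+1.\]
It has rank at most $k$ and weight at most $2(k+1)^2d$. By the hypothesis of the lemma it is tight, which contradicts the maximality of $\Cc$.

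So $m\leq4k+1$. Some essential piece has rank less than $k$. Its weight is at most $(4k^2+k+1)d+4(k+1)^2d\leq8(k+1)^2d$, a contradiction.
\end{proof}

For a face vertex $f$ of $A$, let $\psi(f)$ be the least excess of a concatenation of zero or more steps ending at $f$. This minimum exists. Indeed, for any two such walks with the same start, Claim~\ref{cl:excess} applies to the first followed by the reverse of the second. The reverse of a step is a step, so every step $Q$ from $f$ to $f'$ satisfies $|\psi(f')+k\eta(Q)-\psi(f)|\leq1$.

For a vertex $v$ of $A\cap G$, let $\Psi(v)$ be the set of integers $\psi(f)+k\eta(Q)$, where $Q$ ranges over the walks of weight $0$ from $v$ to a face vertex $f$ whose other vertices lie in $G$. This set is non-empty, because $v$ lies on a triangle of $X-Y$ or on $\partial X$. If $P$ is a walk of weight at most $d$ from $u$ to $v$ in $A\cap G$, then
\begin{equation}\label{eq:potential}
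|b+k\eta(P)-a|\leq1\qquad\text{for all }a\in\Psi(u)\text{ and }b\in\Psi(v).
\end{equation}
In particular, $\Psi(v)$ consists of one integer or of two consecutive integers. Let $\psi(v)$ be their mean. For $1\leq i\leq k$, let $Z_i$ be the set of vertices $v$ with $\psi(v)\equiv i+\frac12\pmod k$. By~\eqref{eq:potential}, a walk in $A\cap G$ between different sets $Z_i$ has weight more than $d$.

Next, we show that $Z_i$ meets every essential cycle. For an edge $e$ of $A$ from $x$ to $y$, the numbers $\psi(x)$ and $\psi(y)+k\eta(e)$ are within $\frac12$ of a common integer. This follows from the definition when $e$ has weight $0$. Otherwise $e$ lies on a triangle of $X-Y$, whose face vertex provides the integer. Now go around an essential cycle and track the value of $\psi$ plus $k$ times the value of $\eta$ on the part traversed. This quantity changes by $\pm k$ in total and never jumps over a point of $\mathbb Z+\frac12$. So the cycle meets $Z_i$.

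Finally, let $Z$ be the set of vertices reachable from $\partial X$ within $A[Z_i]$. Suppose that $Z$ misses $\partial Y$, and remove from $X$ all triangles incident with $Z$. The remaining set contains $Y$, and its boundary lies in $A$ and avoids $Z_i$. This boundary contains an essential cycle, a contradiction. So every $Z_i$ contains a path from $\partial X$ to $\partial Y$.
\end{proof}

\section{Free ports}\label{sec:ports}

\subsection{Fat folios}

Let $F$ be a graph with a family $\Pi$ of disjoint connected subgraphs, called \emph{ports}. A \emph{rooted graph} is a graph $J$ with a map $\sigma\colon\Pi\to V(J)$, not necessarily injective. The vertex $\sigma(W)$ is the \emph{root} of $W$. For a minor of a rooted graph, we require that the branch set of the root of $W$ contain the root of $W$, for every port $W$.

A \emph{realization} of a simple rooted graph $(J,\sigma)$ is a $K$-fat model of $J$ in $F$ such that
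\begin{itemize}
\item every port $W$ is contained in $M_{\sigma(W)}$; and
\item every edge set is at distance at least $K$ from every port.
\end{itemize}
Here all distances are measured in $F$. A \emph{pattern} is a simple rooted graph with at most $h$ vertices that are not roots. The \emph{fat folio} of $F$ is the set of realizable patterns, up to isomorphism. A rooted graph $\Gamma$ is \emph{sound} for $F$ if every pattern that is a minor of $\Gamma$ belongs to the fat folio of $F$.

Soundness is preserved by disjoint unions and by contracting edges of $\Gamma$. It implies $K$-faithfulness, because unused roots can be added to any minor model as singleton branch sets. We need two more operations that preserve it.

\begin{lemma}[Gluing Lemma]\label{lem:gluing}
Let $\Gamma$ be sound for $F$, and obtain $F'$ from $F$ by identifying some vertices that lie in ports. Call the components of the union of the ports in $F'$ \emph{junctions}. Obtain $\Gamma'$ from $\Gamma$ by identifying, for each junction, the roots of all ports in it. Equip $F'$ with any family of ports, each contained in a junction and rooted at the corresponding vertex of $\Gamma'$. Then $\Gamma'$ is sound for $F'$.
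\end{lemma}
\begin{proof}
Take a minor model of a pattern $J$ in $\Gamma'$, with one edge chosen to represent each edge of $J$. By adding isolated vertices to $J$, we may assume that the branch sets cover the images of all roots of $\Gamma$. At most $h$ branch sets contain no such image.

Call the components of the preimage in $\Gamma$ of the branch set of $x$ the \emph{pieces} of $x$. A piece with no root is an entire branch set. So the pieces and the chosen edges form a pattern that is a minor of $\Gamma$. Take a realization of it in $F$. In $F'$, keep its edge sets, and let $M_x$ be the union of the sets of the pieces of $x$. All ports of a junction belong to pieces of the same vertex, and the pieces of $x$ are linked through junctions. Hence $M_x$ is connected and contains the required ports.

Consider a path of length less than $K$ in $F'$ between two of these sets. It lifts to a sequence of paths in $F$, possibly trivial, with breaks at identified port vertices. If there is no break, then the two sets are equal or incident, by fatness in $F$. Otherwise, each of the paths has an end in a port. It therefore meets no edge set, and both its ends lie in the set of one piece. All these pieces belong to the same vertex of $J$, so the two sets are equal. The same lifting shows that edge sets are at distance at least $K$ from the junctions.
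\end{proof}

To \emph{pull} a port $W$ in a rooted graph means to add a new vertex adjacent only to the root of $W$, and to make it the new root of $W$. Other ports keep their roots. We call $W$ \emph{free} if pulling $W$ in any member of the fat folio of $F$ gives a realizable rooted graph.

\begin{lemma}\label{lem:pulling}
Pulling a free port preserves soundness.
\end{lemma}
\begin{proof}
Let $\Gamma$ be sound, and let $a$ and $b$ be the new and the old root of the free port $W$. Take a minor model of a pattern $(J,\sigma)$ in the new graph. If $a$ and $b$ lie in the same branch set, then $J$ is a minor of $\Gamma$ and we are done.

Otherwise, the branch set of $\sigma(W)$ is $\{a\}$. Let $x$ be the vertex whose branch set contains $b$; if there is none, add an isolated vertex $x$ with branch set $\{b\}$. Deleting $\sigma(W)$ and rooting $W$ at $x$ gives a pattern that is a minor of $\Gamma$. Pulling $W$ in this pattern gives a realizable rooted graph, which contains $(J,\sigma)$ as a subgraph.
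\end{proof}

\subsection{The Pumping Lemma}

Let $D$ be a disk or $D=\Tt$. The \emph{ports of $D$} are the components of $\partial D\cap G$, called \emph{boundary ports}, together with the vertices of $S$ in the interior of $D$. They are ports in the graph $G_D$, so we may speak of the fat folio and the free ports of $D$. Put $\delta\coloneqq6K+c$.

\begin{lemma}[Pumping Lemma]\label{lem:pumping}
There is $n$, depending only on $w,h,K,q$, with the following property. Let $X_1\supseteq\dots\supseteq X_n$ be disks of the same cost $\mu\leq c$, and suppose that no set between $X_n$ and $X_1$ is cheaper. Let $W_j$ be a port of $X_j$ for each $j$, and suppose that these ports are pairwise at distance more than $\delta$ in $G$. Then some $W_j$ is a free port of $X_j$.
\end{lemma}
\begin{proof}
We pass to subsequences twice, each time by a pigeonhole argument with a bounded number of classes. This determines $n$.

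\smallskip\noindent\textbf{Step 1, aligning the boundaries.}
Treat costs as capacities in the dual of $\widehat G$. There is an integral flow of value $\mu$ from $X_n$ to $\Tt-X_1$, and it saturates every cut $\partial X_j$. For an oriented edge $e$ of $A(X_1,X_n)$, let $\omega(e)$ be the flow crossing $e$ from left to right. Then $\omega$ sums to $0$ around every triangle of $X_1-X_n$, and to $\pm\mu$ around $\partial X_1$. These cycles generate the cycle space. So, for a suitable sign of $\eta$, the sum of $\omega$ along any closed walk $Q$ is $\mu\eta(Q)$.

We can therefore map $A(X_1,X_n)$ continuously to the circle $\mathbb R/\mu\mathbb Z$, so that vertices go to integer points and each edge $e$ advances linearly by $\omega(e)$. Every essential cycle covers the whole circle. By saturation, each $\partial X_j$ is mapped onto it bijectively.

Let $I_j$ be the image of the spokes of $\partial X_j$; there are at most $2^c$ possibilities for it. Pass to a subsequence in which all $I_j$ equal the same set $I$, and all disks have the same vertices of $S$ in their interiors. The boundaries now have the same number $k\leq c/(2L)=4w+10$ of face vertices, and $I$ has measure $2Lk$. Let $A$ be the annulus between the first and the last remaining disk.

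\smallskip\noindent\textbf{Step 2, linking the ports.}
Suppose that $k\geq1$. Give weight $1$ to the edges of $A\cap G$ that lie on none of the remaining cycles $\partial X_j$, and weight $0$ to all other edges. A spoke covers a part of $I$ of measure at most $L$. An edge of $G$ covers a part of $I$ of measure at most its weight. So an essential cycle with fewer than $k$ face vertices has weight at least $2L>8(k+1)^2\cdot3K$.

Apply Lemma~\ref{lem:annulus} with $d=3K$ to obtain paths $Q_1,\ldots,Q_k$. Each of them meets each $\partial X_j$, and no two meet the same port. As $X_j$ has exactly $k$ boundary ports, $Q_i$ meets exactly one of them; label this port $i$. Let $Z_i$ be the union of $Q_i$ and all ports labelled $i$. Ports have weight $0$, so the sets $Z_i$ are pairwise at distance more than $3K$ in $A\cap G$.

If $k=0$, then each disk has a single boundary port. Since $G$ is connected, $A\cap G$ contains a path $Q_1$ between the two boundaries of $A$. We then set $k\coloneqq1$ and use the same definitions.

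\smallskip\noindent\textbf{Step 3, repeating a folio.}
The labels and the common vertices of $S$ identify the ports of all the disks. There are boundedly many possible fat folios, so some $k+q+2$ of the disks have the same one. Let $Y$ be the last of them. It has at most $k+q$ ports. Each has diameter at most $c$, and so is within distance $3K$ of at most one $W_j$. Hence one of the other disks, $X=X_j$, has its port $W=W_j$ at distance more than $3K$ from all ports of $Y$. In particular, $W$ is a boundary port, say with label $1$.

\smallskip\noindent\textbf{Step 4, making room for an edge.}
We show that $W$ is free. Let $(J,\sigma)$ belong to the fat folio of $X$. Then it also has a realization $(M_z)$ in $G_Y$. Let $B\coloneqq A(X,Y)\cap G$. Let $Z_i'\subseteq Z_i$ consist of the ports of $X$ and $Y$ labelled $i$, together with a subpath $P_i$ of $Q_i$ that joins them in $B$. Add $Z_i'$ to $M_{\sigma(i)}$ for every $i$.

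This gives a realization in $G_X$. To see this, take a path of length less than $K$ between two of the sets, and cut it at $\partial Y$ into subpaths of $B$ and of $G_Y$. A subpath of $B$ has both ends in the same $Z_i'$. A subpath of $G_Y$ with an end on $\partial Y$ has both ends in the same vertex set and meets no edge set. A path of $G_Y$ that avoids $\partial Y$ is covered by the original realization.

Let $g(v)\coloneqq\dist_{G_X}(v,W)$. A path of length at most $3K$ from $W$ avoids $\partial Y$ and so stays in $B$. Hence $g>3K$ on all vertices of the realization outside $W\cup P_1$. Traversing $P_1$ from $W$, let $z$ be its last vertex with $g(z)=2K$. Remove $W$ and the part of $P_1$ before $z$ from $M_{\sigma(1)}$, which remains connected.

Take a shortest path $z_0,\ldots,z_{2K}=z$ from $W$ to $z$ in $G_X$. Use $W\cup\{z_0,\ldots,z_K\}$ as the set of the new root, and $\{z_K,\ldots,z_{2K}\}$ as the set of the new edge. On these two sets, $g$ takes values in $[0,K]$ and in $[K,2K]$, respectively. It is at least $2K$ on $M_{\sigma(1)}$, and more than $3K$ on all other sets and all other ports. We have thus realized the graph obtained from $J$ by pulling $W$.
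\end{proof}

\section{The Fat Minor Conjecture in planar graphs}\label{sec:planar}

Let $\Dd$ be given by Lemma~\ref{lem:decomposition}. The \emph{junctions} of a non-singleton $D\in\Dd$ are the components of the union of the ports of its children. A singleton has one port, which is also its only junction. Every port of $D$ lies in a junction of $D$. Together, the junctions of $D$ have at most $s\coloneqq(4^c+1)c+q$ vertices.

Define a graph $\Lambda$ with one vertex for each junction of each $D\in\Dd$. For every disk $D\in\Dd$ and every port $W$ of $D$, add an edge between the junction of $D$ containing $W$ and the junction of the parent of $D$ containing $W$. Call this edge \emph{rigid} if $W$ is not a free port of $D$. Let $\Gamma$ be obtained from $\Lambda$ by contracting all rigid edges. Root each vertex of $S$ at the junction of $\Tt$ containing it.

\begin{lemma}\label{lem:sound}
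The graph $\Gamma$ is sound for $G$, with the vertices of $S$ as ports. In particular, $\Gamma$ is planar.
\end{lemma}
\begin{proof}
Define $\Gamma_D$ in the same way from the junctions of $D$ and its descendants, and root each port of $D$ at its junction. We show by induction that $\Gamma_D$ is sound for $G_D$. For a singleton, $\Gamma_D$ is one vertex and this is clear.

Otherwise, $G_D$ arises from the disjoint union of the graphs $G_{D'}$, over the children $D'$ of $D$, by identifying port vertices. Correspondingly, $\Gamma_D$ arises from the graphs $\Gamma_{D'}$ by pulling all free ports and then identifying the roots in each junction. Lemmas~\ref{lem:pulling} and~\ref{lem:gluing} complete the induction.
\end{proof}

The \emph{spread} of a path in $\Lambda$ is the diameter, measured in $G$, of the union of its junctions.

\begin{lemma}\label{lem:spread}
Paths of $\Lambda$ consisting of rigid edges have bounded spread.
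\end{lemma}
\begin{proof}
We first show that a path of large spread goes deep into some disk.

\begin{claim}\label{cl:descend}
For every $\ell$ there is $\ell'$ with the following property. For every path $P$ of spread at least $\ell'$, there are a subpath $P'$ of spread at least $\ell$ and a disk $D\in\Dd$ such that
\begin{itemize}
\item $P$ visits a junction of the parent of $D$; and
\item every junction of $P'$ belongs to $D$ or to a descendant of $D$, and is at distance more than $\delta$ from all ports of $D$.
\end{itemize}
\end{claim}
\begin{proof}[Proof of the claim]
Let $E$ be the highest member of $\Dd$ with a junction on $P$. Let $U$ be the union of the junctions of $E$, so $|U|\leq s$. Let $o$ be one of two vertices attaining the spread of $P$. Consecutive junctions of $P$ intersect, so their distances from $o$ differ by at most $s$. Along $P$, these distances range from $0$ to at least $\ell'-s$.

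If $\ell'$ is large, then $(0,\ell'-s)$ contains an interval of length $\ell+2s$ whose points differ by more than $\delta+s$ from every $\dist_G(o,u)$ with $u\in U$. There is a subpath $P'$ on which the distance from $o$ stays in this interval and varies by at least $\ell$. Its junctions are at distance more than $\delta$ from $U$. In particular, $P'$ visits no junction of $E$, so it stays in the subtree of one child $D$ of $E$. The ports of $D$ lie in $U$.
\end{proof}

Let $N$ be large, and suppose that $P_1$ is a rigid path whose spread is large in terms of $N$. Iterating Claim~\ref{cl:descend} gives paths $P_1\supseteq\dots\supseteq P_{N+1}$ and disks $D_1\supsetneq\dots\supsetneq D_N$, where $P_{i+1}$ and $D_i$ are obtained from $P_i$. For $2\leq i<N$, let the $i$-th \emph{block} consist of all $D\in\Dd$ with $D_i\supseteq D\supsetneq D_{i+1}$.

Let $D$ be in the $i$-th block. The path $P_i$ visits junctions both inside and outside the subtree of $D$. So it uses the edge of some port $W(D)$ of $D$, and this port is not free. It lies in $D_{i-1}$, at distance more than $\delta$ from the ports of $D_{i-1}$. Every path of $G$ from $W(D)$ to a port of an ancestor of $D_{i-1}$ meets a port of $D_{i-1}$. Hence the ports $W(D)$ from distinct non-consecutive blocks are at distance more than $\delta$.

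Record the least cost in each block. A long enough sequence of integers from $[1,c]$ has $2n$ equal terms with no smaller term between them. Indeed, either its minimum occurs $2n$ times, or we pass to a long stretch that avoids the minimum and repeat. Apply this with $n$ from Lemma~\ref{lem:pumping}, and take a cheapest disk from every second one of the $2n$ blocks.

We get disks $X_1\supseteq\dots\supseteq X_n$ of equal cost, with no cheaper member of $\Dd$ between them. By (D3), there is no cheaper set between them at all. Lemma~\ref{lem:pumping} now says that some $W(X_j)$ is free, a contradiction.
\end{proof}

\begin{theorem}\label{thm:rooted}
For all $w,h,K,q$ there is $\lambda$ such that the following holds. Let $G$ be a planar graph of treewidth at most $w$, and let $S\subseteq V(G)$ with $|S|\leq q$. Then there is a $\lambda$-quasi-isometry $f$ from $G$ to a graph which, when rooted by $f|_S$, is sound for $G$ with the vertices of $S$ as ports.
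\end{theorem}
\begin{proof}
Components can be treated separately, and isolated vertices are trivial, so we may use the construction above. For $v\in V(G)$, let $R_v$ be the image in $\Gamma$ of the set of junctions containing $v$. These sets cover $V(\Gamma)$.

We check that $R_v$ is connected. If $v\in S$, let $D_v\coloneqq\Tt$. Otherwise, let $D_v$ be the smallest member of $\Dd$ containing all triangles at $v$. If a junction of $D$ contains $v$, then $D\subseteq D_v$. If moreover $D\neq D_v$, then $v$ lies in a port of $D$, so this junction is adjacent to a junction of the parent containing $v$. All these junctions are therefore connected to the unique junction of $D_v$ containing $v$.

If $uv\in E(G)$, then the junction of a triangle on $uv$ lies in $R_u\cap R_v$. Conversely, adjacent junctions intersect, so by Lemma~\ref{lem:spread} the distance $\dist_G(u,v)$ is bounded whenever $R_u$ and $R_v$ touch. Apply Corollary~\ref{cor:regions} with $a=1$, sending each vertex of $S$ to its root. The resulting contraction of $\Gamma$ is sound by Lemma~\ref{lem:sound}.
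\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for the sphere]
We may assume that $G$ is connected. Apply Corollary~\ref{cor:regions} with $\Gamma=G$, $R_v=\Ball^K(v)$, $a=K$, and $b=3K$. We get a contraction $G'$ of $G$ for which the contraction map is an $O(K)$-quasi-isometry. Vertices at distance at most $K$ in $G$ are at distance at most $3\alpha$ in $G'$. So, for $K_0\coloneqq3\alpha+1$, every $K_0$-fat minor of $G'$ is a $K$-fat minor of $G$.

Suppose that the treewidth of $G'$ is large in terms of $h$. Then $G'$ contains a large wall~\cite{GM5}, and hence a railed nest of large order. By Observation~\ref{obs:grid}, every planar graph on at most $h$ vertices is a $K_0$-fat minor of $G'$. So $G'$ itself is the required graph. Otherwise, apply Theorem~\ref{thm:rooted} to $G'$ with fatness $K_0$ and $S=\emptyset$. The constant depends only on $h$, so the composed map is a $c_hK$-quasi-isometry.
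\end{proof}

\section{The Fat Minor Conjecture in surface-embeddable graphs}\label{sec:genus}

\subsection{Bounded treewidth}

\begin{theorem}\label{thm:btw}
For all $\Sigma,w,h,K$ there is $\lambda$ such that every graph $G$ of treewidth at most $w$ that is embeddable in $\Sigma$ is $\lambda$-quasi-isometric to a graph that is $K$-faithful to $G$.
\end{theorem}
\begin{proof}
On a surface other than the sphere, large representativity forces a large grid minor~\cite{GM7}. So some non-contractible simple closed curve meets $G$ in a bounded number of points, all of them vertices. Cut along it, splitting each of these vertices in two, and cap the holes with disks. This gives one or two surfaces of smaller Euler genus, and the treewidth stays bounded.

By repeating this, we obtain a planar graph $G^\circ$ of bounded treewidth and a set $S$ of bounded size, such that $G$ arises from $G^\circ$ by identifying vertices of $S$. Let $f\colon V(G^\circ)\to V(\Gamma^\circ)$ be the $\lambda_0$-quasi-isometry given by Theorem~\ref{thm:rooted}. Make the corresponding identifications in $\Gamma^\circ$ to obtain $\Gamma$. By Lemma~\ref{lem:gluing}, $\Gamma$ is $K$-faithful to $G$.

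The map $f$ induces a map from $G$ to $\Gamma$. It sends edges to pairs at distance at most $2\lambda_0$, and every vertex is within distance $\lambda_0$ of its image. A shortest path of $\Gamma$ between two image vertices splits into at most $|S|+1$ paths of $\Gamma^\circ$ with ends in the image of $f$. Two vertices of $S$ with the same image in $\Gamma$ are at distance at most $|S|\lambda_0^2$ in $G$. Hence the induced map is a quasi-isometry with a bounded constant.
\end{proof}

\subsection{Skeletons}

Combing applies to families of paths, so we need models whose vertex sets are small. We start with a variant of the tripod lemma of Distel, Giocanti, Hodor, Legrand-Duchesne, and Micek~\cite{Gallai}. Like them, we use it to attach paths to a fat model one at a time.

\begin{lemma}\label{lem:tripod}
Let $T,A_1,A_2,A_3$ be connected sets with $\dist(A_i,T)=\ell\geq1$, and let $B_i$ be a shortest $A_i$-$T$-path. Suppose that the sets $A_i\cup B_i$ are pairwise at distance at least $\ell$. Then, by adding vertices of $\Ball^\ell(T)$, the sets $A_i$ can be enlarged to connected sets that are pairwise at distance at least $\ell$ and are all within distance $3\ell$ of one vertex of $T$.
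\end{lemma}
\begin{proof}
We use induction on $|T|$. If some vertex of $T$ is within distance $3\ell$ of two of the sets, say $A_1$ and $A_2$, then it suffices to replace $A_3$ by $A_3\cup B_3\cup T$.

Otherwise $|T|\geq2$. Delete a vertex of $T$ so that the rest, $T'$, is connected. Let $B_i'$ be a shortest $A_i$-$T'$-path; it has length $\ell$ or $\ell+1$. If a vertex of $B_i'-A_i$ were at distance less than $\ell$ from $A_j\cup B_j'$ for some $j\neq i$, then the end of $B_i'$ in $T'$ would be within distance $3\ell$ of both $A_i$ and $A_j$. So the sets $A_i\cup B_i'$ are pairwise at distance at least $\ell$. Whenever $B_i'$ has length $\ell+1$, add its second vertex to $A_i$. Now apply induction to $T'$.
\end{proof}

To \emph{expand} a vertex means either to leave it unchanged, or to replace it by a tree and distribute its edges so that all vertices of the tree have degree at least $3$. An \emph{expansion} of a graph is obtained by expanding its vertices. An expansion of an expansion is again an expansion. A $K$-fat model of an expansion of $H$ gives one of $H$, by merging the sets of each tree.

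\begin{lemma}\label{lem:shrink}
For all $K,p\geq1$ there is $R$ with the following property. Given an $R$-fat model of a graph $J$ and a vertex $x$ of degree at most $p$, there is a $K$-fat model of a graph obtained from $J$ by expanding $x$ such that
\begin{itemize}
\item the vertices replacing $x$ have sets of size at most $R$;
\item all other vertex sets are unchanged; and
\item every vertex added to a set lies in $\Ball^R(M_x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $\ell_j\coloneqq20^{p-j}K$ and $R\coloneqq30\ell_1$. Let $y_1,\ldots,y_m$ be the neighbors of $x$; the case $m=0$ is trivial. In the set of the edge $xy_i$, take a path from $M_{y_i}$ to $M_x$ and stop at its first vertex at distance $10\ell_1$ from $M_x$. Call this path $A_i$, and let $B_i$ be a shortest path from its last vertex to $M_x$. Let $o$ be the end of $B_1$ in $M_x$.

For $j=1,\ldots,m$ we build an $\ell_j$-fat model of a tree in which $A_1,\ldots,A_j$ are sets of leaves. Its other vertex sets are called \emph{cores}, and one of them contains $o$. All cores and edge sets will lie within distance $\ell_1+\dots+\ell_{j-1}<2\ell_1$ of $M_x\cup B_1\cup\dots\cup B_j$. For $j=1$, take the core $\{o\}$ and the edge set $B_1$.

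Suppose that the model for $j$ is built, and put $\ell\coloneqq\ell_{j+1}$. Each edge set contains a path whose ends are at distance exactly $4\ell$ from the two incident vertex sets, respectively, and which comes no closer to either. Replace the edge set by this \emph{middle path} together with two shortest paths from its ends to the vertex sets. The model remains $12\ell$-fat.

Walk from $A_{j+1}$ along $B_{j+1}$ and then within $M_x$ towards $o$. Stop at the first vertex $z$ that is within distance $6\ell$ of a core or within distance $\ell$ of an edge set. Let $Q$ be the path traversed. Note that $A_{j+1}$ is at distance at least $8\ell_1$ from the model, and $Q$ is at distance at least $10\ell_1$ from $A_1,\ldots,A_j$.

\smallskip\noindent\textbf{Case 1, $z$ is within distance $6\ell$ of a core.}
Add to this core a shortest path from $z$, and use $Q$ as the set of a new edge leading to $A_{j+1}$. The model is $\ell$-fat.

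\smallskip\noindent\textbf{Case 2, otherwise.}
Then $z$ is at distance exactly $\ell$ from the middle path $T$ of some edge $uv$. Apply Lemma~\ref{lem:tripod} to $T$ and to three sets: $Q$, and the first $3\ell$ edges of each of the two shortest paths leading from the sets of $u$ and $v$ to $T$. Its hypotheses hold because $Q$ is at distance at least $6\ell$ from the sets of $u$ and $v$.

Join the resulting vertex of $T$ to the three enlarged sets by shortest paths, and let their union be a new core. The three enlarged sets replace the set of $uv$, and connect the new core to $u$, $v$, and $A_{j+1}$. Apart from $Q$, everything new lies in $\Ball^{3\ell}(T)$. This ball is at distance at least $\ell$ from the sets of $u$ and $v$, and at least $9\ell$ from all other sets of the model. So the model is $\ell$-fat.

\smallskip
Each step adds at most $9\ell+1$ vertices to the cores, so their sizes stay below $R$. After the last step, if $m\geq2$ and the core containing $o$ is a leaf, delete it and its edge. If $m\geq3$, merge every core of degree $2$ with its two edge sets. Finally, merge each $A_i$ with its incident edge set, and put the tree in place of $x$. All new material lies within distance $12\ell_1$ of $M_x$, so it is far from the rest of the original model.
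\end{proof}

From now on, fix $\Sigma$, $h$, and $K$. An expansion of a graph on at most $h$ vertices has at most $h^2$ vertices, each of degree at most $h$. Applying Lemma~\ref{lem:shrink} repeatedly, we obtain $R\geq3K$, depending only on $h$ and $K$, with the following property.
\begin{itemize}
\item[$(\ast)$] In an $R$-fat model of any graph, up to $h^2$ chosen vertices of degree at most $h$ can be expanded into vertices with sets of size at most $R$. The new model is $3K$-fat, the other vertex sets are unchanged, and all added vertices are within distance $R$ of the original sets of the chosen vertices.
\end{itemize}

Let $|V(H)|\leq h$. An \emph{$H$-skeleton} consists of an expansion $J$ of $H$, a connected \emph{core} $N_x$ of size at most $R$ for each $x\in V(J)$, and a path $P_e$ for each $e\in E(J)$, such that
\begin{itemize}
\item the cores are pairwise at distance at least $3K$, and the paths are pairwise at distance at least $2K$; and
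\item every path is at distance at least $K$ from every core, and the ends of $P_{xy}$ are at distance exactly $K$ from $N_x$ and $N_y$, respectively.
\end{itemize}

\begin{observation}\label{obs:skeleton}
A graph with an $R$-fat model of $H$ has an $H$-skeleton. A graph with an $H$-skeleton has a $K$-fat model of $H$.
\end{observation}
\begin{proof}
For the first assertion, apply $(\ast)$ to all vertices and shrink the edge sets to suitable paths. For the second, add to each core shortest paths to the ends of its incident paths. This gives a $K$-fat model of $J$.
\end{proof}

\subsection{The Evacuation Lemma}

The advantage of skeletons is that they can be rerouted with no loss in the parameters. We use the Linkage Combing Lemma of Golovach, Stamoulis, and Thilikos, whose planar case plays the corresponding role in~\cite{BPP}.

\begin{proposition}[{\cite[Corollary 2]{GST}}]\label{prop:combing}
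For every surface $\Sigma$ and all $k,d$ there are $a,b$ with the following property. Let $G$ be embedded in $\Sigma$ and have a railed nest with cycles $C_1,\ldots,C_p$, where $p>2a$ is odd. Let $\Af$ be the closed annulus between $C_1$ and $C_p$, and let $I$ be a set of $b$ rails. Suppose that $G$ has at most $k$ given paths, pairwise at distance more than $d$, with no ends in $\Af$. Then there are paths with the same pairs of ends, pairwise at distance more than $d$, such that
\begin{itemize}
\item outside $\Af$, they are contained in the union of the given paths; and
\item between $C_{a+1}$ and $C_{p-a}$, they are contained in the union of the rails in $I$.
\end{itemize}
\end{proposition}

\begin{lemma}[Evacuation Lemma]\label{lem:evacuation}
There is $t$, depending only on $\Sigma,h,K$, with the following property. If a graph embedded in $\Sigma$ has an $H$-skeleton and a railed nest of order $t$, then it has an $H$-skeleton disjoint from the disk $\Delta_{3K+1}$ of the nest.
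\end{lemma}
\begin{proof}
There are at most $h^2$ cores, and each set $\Ball^{3K}(N_x)$ has diameter at most $R+6K$. So, for large $t$, many consecutive cycles of the nest span an annulus $\Af$ that is disjoint from these sets and from $\Delta_{3K+1}$. Apply Proposition~\ref{prop:combing} in $\Af$ to the paths of the skeleton, with $d=2K-1$. The numbers $a,b$ do not depend on $t$. We may therefore choose $I$ to consist of rails of an $R$-sparse grid, spaced as widely in that grid as we wish.

The new paths again form a skeleton, because everything added to them lies in $\Af$ and is far from the cores. They have no ends in $\Af$. So, in the interior of a wide annulus $\Af'\subseteq\Af$, they coincide with some of the rails in $I$. Let $C_m$ be a middle cycle of $\Af'$.

Consider the part of the skeleton in $\Delta_m$. Extend each core in this disk by shortest paths to the ends of its incident paths, and contract the result to a vertex. Also contract to a leaf each intersection of a used rail with $C_m$. We obtain a graph $J_0$ on at most $h^2+b$ vertices, drawn in a disk with these leaves on its boundary.

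By Observation~\ref{obs:grid} and the remark following it, $J_0$ has an $R$-fat model in $\Af'$ of the following form. The sets of the boundary leaves are the segments of the corresponding rails between $C_m$ and $C_{m+3R}$. All other sets lie in $\Delta_m$. The whole model is separated from the boundary of $\Af'$ by more than $R$ cycles. Apply $(\ast)$ to the vertices of $J_0$ that came from cores. The result is a $3K$-fat model in $\Af'$. Its sets other than the rail segments lie in $\Delta_{m+R}$; call these sets \emph{fresh}.

Delete the part of the skeleton in the interior of $\Delta_m$ and insert the fresh sets. The rail segments join the fresh edge sets to the remaining parts of the old paths, in the same way as before. These remaining parts, except for the rail segments, lie outside $\Delta_{m+3R}$. So they are at distance at least $2R$ from the fresh sets. The remaining old cores are at distance more than $3K$ from $\Af$.

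Thus the connected sets representing different edges are at distance at least $2K$, and the cores are pairwise at distance at least $3K$. Shrink these connected sets to paths, stopping at distance $K$ from the incident fresh cores. This gives an $H$-skeleton disjoint from $\Delta_{3K+1}$.
\end{proof}

\subsection{The final proof}

We also need the irrelevant vertex theorem of Robertson and Seymour, in the special case of a wall with a planar compass.

\begin{proposition}[\cite{GM13,GM22}]\label{prop:irrelevant}
For every $h$ there is $t'$ with the following property. Suppose that a subgraph $\Gamma'$ of a graph $\Gamma$ is embedded in a closed disk and contains a wall of height $t'$ whose perimeter is the boundary of the disk. Suppose also that $\Gamma'$ contains every edge of $\Gamma$ incident with a vertex in the interior of the disk. If $v$ is a central vertex of the wall, then $\Gamma$ and $\Gamma-v$ have the same minors on at most $h$ vertices.
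\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ be embedded in $\Sigma$, and take $t$ and $t'$ from Lemma~\ref{lem:evacuation} and Proposition~\ref{prop:irrelevant}. Call an edge \emph{deep} if it runs through the interior of the disk $\Delta_1$ of some railed nest of order $t$. Let $N\geq\max\{R,|V(G)|\}$ be a large integer. None of the bounds below depends on $N$.

\smallskip\noindent\textbf{Step 1, stretching the deep edges.}
Let $G_1$ be obtained from $G$ by replacing every deep edge with a path of length $N$. We claim that every $R$-fat minor $H$ of $G_1$ on at most $h$ vertices is a $K$-fat minor of $G$.

By Observation~\ref{obs:skeleton}, $G_1$ has an $H$-skeleton. Undo the subdivisions one edge at a time; the nests persist throughout. Before restoring an edge $e$, apply Lemma~\ref{lem:evacuation} to a nest witnessing that $e$ is deep. No path of length at most $3K$ from the new skeleton reaches $\Delta_1$, so it remains a skeleton when $e$ is restored. Eventually we get an $H$-skeleton in $G$, and Observation~\ref{obs:skeleton} proves the claim.

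\smallskip\noindent\textbf{Step 2, reducing the treewidth.}
Starting from $G$, repeat the following for as long as possible. Find a wall of height $t'$ drawn in a closed disk bounded by its perimeter, such that every edge of $G$ with an end in this disk is deep. Delete a central vertex of this wall. Let $G^-$ be the final graph.

The treewidth of $G^-$ is bounded. Otherwise $G^-$ has a huge wall~\cite{GM5}. Since $\Sigma$ is fixed, a large subwall is drawn in a disk bounded by its perimeter~\cite{MT,Thomassen}. Its outer layers and vertical paths give a railed nest of order $t$ that surrounds a subwall of height $t'$. The process could then continue.

Let $G_2$ be the subgraph of $G_1$ corresponding to $G^-$. All edges at deleted vertices are deep, so a path of $G_1$ that leaves $G_2$ and returns has length at least $N$. Hence $R$-fat models in $G_2$ are $R$-fat in $G_1$. By Theorem~\ref{thm:btw}, there is a $\lambda_0$-quasi-isometry $f$ from $G_2$ to a graph $\Gamma_2$ that is $R$-faithful to $G_2$, where $\lambda_0$ is bounded. By Step~1, $\Gamma_2$ is $K$-faithful to $G$.

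\smallskip\noindent\textbf{Step 3, shortening the deep edges again.}
Call the components of $G^-$ minus the deep edges \emph{islands}. For an island $C$, let $\Gamma_C$ be the subgraph of $\Gamma_2$ induced by the ball of radius $r\coloneqq8\lambda_0^3$ around $f(C)$. Distances within $C$ agree with those in $G_2$. So $f$ is a quasi-isometry from $C$ to $\Gamma_C$, with a bounded constant. For large $N$, the graphs $\Gamma_C$ are pairwise disjoint.

For a deep edge $e=uv$ of $G^-$, join the images of consecutive vertices of its subdivision by shortest paths. This gives a walk $Q_e$ in $\Gamma_2$. Suppose that $Q_e$ and $Q_{e'}$ share a vertex $y$, where $e\neq e'$. Then the two subdivided edges have vertices whose images are within distance $2\lambda_0$ of $y$. These vertices are at distance at most $5\lambda_0^2$ from each other, so the first is within that distance of $u$ or $v$. Hence $y$ is within distance $r$ of $f(u)$ or $f(v)$. The walks are therefore disjoint outside the graphs $\Gamma_C$.

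Similarly, $Q_e$ can meet $\Gamma_C$ only within a bounded number of steps from one of its ends, and the corresponding end of $e$ must lie in $C$. Follow $Q_e$ from its middle in both directions until it first reaches one of the graphs $\Gamma_C$, and contract this subwalk to an edge. The ends of this edge are at bounded distance from $f(u)$ and $f(v)$ within the respective graphs $\Gamma_C$.

Keep only these edges and the graphs $\Gamma_C$, and contract $\Gamma_C$ to a vertex whenever $C$ is a single vertex. The result is a minor $\Gamma^-$ of $\Gamma_2$, so it is $K$-faithful to $G$.

\smallskip\noindent\textbf{Step 4, restoring the deleted vertices.}
Every vertex in a disk used in Step~2 is incident only with deep edges. So those that survive in $G^-$ are single-vertex islands, and they appear in $\Gamma^-$ with exactly their original edges. We can therefore put the deleted vertices back into $\Gamma^-$, in reverse order. Each time, the contents of the corresponding disk are the same as at the time of the deletion. By Proposition~\ref{prop:irrelevant}, no new minor on at most $h$ vertices appears. So the final graph $\Gamma$ is $K$-faithful to $G$.

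Map $G$ to $\Gamma$ by $f$ on the islands and by the identity on the restored vertices. In the other direction, send each vertex of $\Gamma_C$ to a vertex of $C$ whose image is within distance $r$, and fix the restored vertices. By Step~3, both maps send adjacent vertices to vertices at bounded distance. Both compositions move every vertex a bounded distance. Hence $G$ is $\lambda$-quasi-isometric to $\Gamma$, where $\lambda$ depends only on $\Sigma$, $h$, and $K$.
\end{proof}

\end{document}
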